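\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Rb}{\overline{\mathcal{R}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ps}{\par\smallskip}
\newtheorem{theointro}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\begin{document}

\title[Prym curves of genus $11$]{The moduli space of Prym curves of genus $11$ is of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gaussian maps of a general Prym curve of genus $11$ define a tensor of format $11\times30\times10$. We prove that this tensor is semistable, by specializing to a union of $20$ lines whose dual graph is the Desargues graph. Its invariants give effective divisors of small slope on the moduli space $\Rb_{11}$, and we deduce that $\Rb_{11}$ is of general type.
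\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathcal R_g$ be the moduli space of pairs $(C,\eta)$, with $C$ a smooth complex curve of genus $g$ and $\eta$ a line bundle of order $2$ on $C$, and let $\Rb_g$ be its compactification by Prym curves. This variety is uniruled for $g\le9$ and of general type for $g\ge13$. Farkas and Verra \cite{FV24} single out $g=10$ and $g=11$ as the two genera for which its birational type has not even been conjectured. We settle the second case.

\begin{theointro}\label{mainthm} The variety $\Rb_{11}$ is of general type. \end{theointro}

By the generic Torelli theorem \cite{FS}, the locus of Prym varieties in $\mathcal A_{10}$ is thus of general type as well. \ps

The underlying moduli space $\Mb_{11}$ is uniruled, and it carries a Brill--Noether divisor of slope $7$. If we disregard curves with a separating node, the pull-back of that divisor is a multiple of the class $\beta$ below, and the canonical class of $\Rb_{11}$ is $K$:
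$$\beta=7\lambda-(\delta_0'+\delta_0'')-2\delta_0^{\rm ram},\qquad K=13\lambda-2(\delta_0'+\delta_0'')-3\delta_0^{\rm ram}.$$
The main step is to find an effective class on the other side of $K$.

\begin{theointro}\label{thmdiv} Over the locus of irreducible stable curves with at most one node, a positive multiple of the class
$$48K-19\beta\,=\,491\lambda-77(\delta_0'+\delta_0'')-106\,\delta_0^{\rm ram}$$
is effective. \end{theointro}

Let us describe the divisors in question. Set $L=\omega_C\otimes\eta$. The sections of $\omega_C\boxtimes L$ vanishing to order $2$ on the diagonal of $C\times C$ form a vector space $G$, of dimension $30$ for $(C,\eta)$ general. We also have a complex
$$\Sym^3H^0(L)\longrightarrow H^0(L)\otimes H^0(L^2)\longrightarrow H^0(\omega_C\otimes L^3),$$
whose terms have dimensions $220$, $300$ and $70$. Its middle homology $B$ has dimension $10$ in general. Multiplication of sections gives a tensor
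$$\tau\,:\,H^0(\omega_C)\otimes G\longrightarrow B,$$
and the divisors of Theorem \ref{thmdiv} are cut out by the $\SL_{11}\times\SL_{30}\times\SL_{10}$-invariants of $\tau$ (see \S\ref{secttensor}). \ps

The difficulty is to show that one of these invariants is nonzero. We do so near a very symmetric stable curve (\S\ref{sectdesargues}). The space $B$ has dimension $12$ at that curve, but a first order deformation brings it down to $10$ while retaining a symmetry group of order $10$. Semistability then reduces to the non vanishing of six determinants of size $3$, which we check modulo $11$ in \S\ref{sectss}. All the numerical data are displayed, and no computer is needed. \ps

Here is what was known about the other genera. The space $\mathcal R_g$ is unirational for $g\le7$ and uniruled for $g=8,9$: see \cite{FV24} and the references there. Farkas and Ludwig \cite{FL} computed the canonical class of $\Rb_g$, proved that its pluricanonical forms extend to a desingularization, and showed that it is of general type for $g=14$ and $g\ge17$. The genera $15$, $13$ and $16$ were treated respectively by Bruns \cite{Br}, Farkas--Jensen--Payne \cite{FJP} and Farkas \cite{Fa}. The last two papers use theta divisors of rank $2$ bundles, as we do in \S\ref{sectK3}. The principle that semistability yields effective classes goes back to Cornalba and Harris \cite{CH}. For $(C,\eta)$ general, $B$ is the group $H^1(\mathcal I_C^2(3))$ of the Prym-canonical model, whose analogue for canonical curves was studied by Wahl \cite{Wa} and Arbarello--Bruno--Sernesi \cite{ABS}. Graph curves are due to Bayer and Eisenbud \cite{BE}, and their use for Gaussian maps to Ciliberto, Harris and Miranda \cite{CHM}. See also \cite{BF} for Gaussian maps of Prym curves.

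\bigskip
\begin{center}{\sc General notations and conventions}\end{center}

We work over $\C$, and Picard groups have rational coefficients. We call a class {\it effective} if a positive multiple of it is the class of an effective divisor. \par
We follow \cite[\S1]{FL} for Prym curves $(X,\eta)$ and for the finite map $\pi:\Rb_{11}\to\Mb_{11}$. Let $\UU$ be the smooth open substack of Prym curves whose stable model is irreducible with at most one node. Its boundary consists of three irreducible divisors, lying over the curves $C/(x\sim y)$ with $C$ smooth of genus $10$. Along $\Delta_0'$ (resp.\ $\Delta_0''$) we have $X=C/(x\sim y)$, and the pull-back $\eta_C$ of $\eta$ to $C$ is nontrivial (resp.\ trivial). Along $\Delta_0^{\rm ram}$, the curve $X$ is the union of $C$ and of an {\it exceptional} line joining $x$ and $y$. The bundle $\eta$ has degree $1$ on this line, and $\eta_C^2\simeq\OO_C(-x-y)$. We set
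$$\rho=\delta_0^{\rm ram},\qquad \delta=\pi^*\delta_0=\delta_0'+\delta_0''+2\rho,$$
so that $K=13\lambda-2\delta+\rho$ and $\beta=7\lambda-\delta$ on $\UU$. \par
We denote by $\omega$ the dualizing sheaf of a curve, or of a family of curves, by $\Omega$ its sheaf of K\"ahler differentials, and we set $L=\omega\otimes\eta$. For line bundles $M$ and $M'$, the {\it Gaussian map} sends an element $\sum m_i\otimes m_i'$ of the kernel of $H^0(M)\otimes H^0(M')\to H^0(M\otimes M')$ to $\sum m_i\,dm_i'\in H^0(\Omega\otimes M\otimes M')$. \par
A tensor with three factors is {\it semistable} if some nonconstant homogeneous polynomial, invariant under the product of the three special linear groups, does not vanish on it.

{\small\tableofcontents}

\section{The tensor $\tau$}\label{secttensor}

Let $f:\mathcal X\to\UU$ be the universal Prym curve. Its total space is smooth, and we have $\eta^2=\OO(-\mathcal E)$ with $\mathcal E$ the union of the exceptional lines \cite[\S1.1]{FL}. Set
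$$E=f_*\omega,\qquad E'=f_*(\omega\otimes\eta^2),\qquad F=f_*L.$$
The sheaf $E'$ is the kernel of the residue map $E\to\OO_{\Delta_0^{\rm ram}}$ (locally defined up to sign), which is onto. So $E'$ is a vector bundle of rank $11$ and class $\lambda-\rho$.

We have $f_*(c_1(\omega)c_1(\eta))=0$ and $f_*(c_1(\eta)^2)=-\rho/2$ ({\it loc.\ cit.}). The Grothendieck--Riemann--Roch formula thus reads
$$c_1\big(Rf_*(\omega^m\otimes\eta^k)\big)=\lambda+\tbinom m2(12\lambda-\delta)-\tfrac{k^2}4\rho.$$
Replacing one factor $\omega$ by $\Omega$ subtracts the class $\delta$ of the locus of nodes. The five sheaves in Table \ref{tablec1} have no $H^1$ on the fibers of $f$, so their direct images are vector bundles compatible with base change.

\begin{table}[htp]
{\small\renewcommand{\arraystretch}{1.6}
\begin{tabular}{c||c|c|c|c|c}
sheaf & $L$ & $L^2$ & $\omega\otimes L$ & $\Omega\otimes\omega\otimes L$ & $\Omega\otimes L^3$\\ \hline
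rank & $10$ & $30$ & $30$ & $50$ & $70$\\ \hline
$c_1$ & $\lambda-\frac14\rho$ & $13\lambda-\delta-\rho$ & $13\lambda-\delta-\frac14\rho$ & $37\lambda-4\delta-\frac14\rho$ & $73\lambda-7\delta-\frac94\rho$
\end{tabular}}
\medskip
\caption{{\small Ranks and classes of direct images.}}\label{tablec1}
\end{table}

Let $G\subset E\otimes F$ be the kernel of the Gaussian map of $\omega$ and $L$. Consider also the complex
$$\Sym^3F\overset{\partial}{\longrightarrow}F\otimes f_*L^2\overset{\varphi}{\longrightarrow}f_*(\Omega\otimes L^3),$$
$$\partial(s^3)=s\otimes s^2,\qquad\varphi(s\otimes u)=2u\,ds-s\,du.$$
The last expression is computed in a local trivialization of $L$, and does not depend on it. Set $B=\ker\varphi/\operatorname{im}\partial$.

Let $w$ and $\gamma=\sum w_i\otimes s_i$ be local sections of $E'$ and $G$. Each $ww_i$ is a section of $L^2$. On smooth fibers we have $\sum w_is_i=\sum w_i\,ds_i=\sum s_i\,dw_i=0$, so $\varphi$ kills $\sum s_i\otimes ww_i$. This defines a morphism of sheaves on $\UU$
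$$\tau:E'\otimes G\longrightarrow B,\qquad w\otimes\gamma\longmapsto\sum s_i\otimes ww_i.$$
These definitions also make sense near any stable curve $X$ equipped with a line bundle $\eta$ of order $2$, where $E'=E$. The next two propositions will be proved in \S\ref{sectss} and \S\ref{sectsurj}.

\begin{prop}\label{propss} At a general point of $\UU$, the multiplication map and the Gaussian map of $\omega$ and $L$ are surjective, $\varphi$ is surjective, $\partial$ is injective, and $\tau$ is semistable. \end{prop}

\begin{prop}\label{propsurj} The map $\varphi$ is surjective outside a closed subset of codimension $\ge2$ of $\UU$. \end{prop}

\begin{proof} {\it (Propositions \ref{propss} and \ref{propsurj} imply Theorem \ref{thmdiv})} The sheaves $G$ and $B$ have ranks $30$ and $10$. Let $B^\flat$ be the quotient of $B$ by its torsion. After removing a closed subset of codimension $\ge 2$, we may assume that $G$ and $B^\flat$ are locally free and that $\varphi$ is onto. By Table \ref{tablec1} we have
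$$c_1(B)=30c_1(F)+10c_1(f_*L^2)-66c_1(F)-c_1(f_*(\Omega\otimes L^3))=21\lambda-3\delta+\tfrac54\rho.$$
Computing $c_1(G)$ in the same way, we obtain
$$c_1(B^\flat)=21\lambda-3\delta+\tfrac54\rho-Z_1,\qquad c_1(G)=-29\lambda+5\delta-\tfrac94\rho+Z_2.$$
Here $Z_1$ and $Z_2$ are effective: they come from the torsion of $B$ and from the cokernels of the two maps defining $G$.

Choose an invariant polynomial, of degree $d>0$, which does not vanish on $\tau$ at a general point. Its value on $\tau$ is a nonzero section of
$$(\det B^\flat)^{d/10}\otimes(\det G)^{-d/30}\otimes(\det E')^{-d/11}.$$
So $33c_1(B^\flat)-11c_1(G)-30c_1(E')$ is effective. Adding $33Z_1+11Z_2$ gives the class $982\lambda-154\delta+96\rho=2(48K-19\beta)$.
\end{proof}

\section{K3 surfaces and the canonical class of $\Rb_{11}$}\label{sectK3}

In this section we deduce Theorem \ref{mainthm} from Theorem \ref{thmdiv}. We need one more effective class, and it is enough to know it modulo $\beta$.

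\begin{lemm}\label{lemmV} Let $S$ be a K3 surface whose Picard group is generated by an ample class $H$ with $H^2=20$. There is a rank $2$ bundle $\mathcal V$ on $S$, with $c_1=H$ and $c_2=7$, such that each smooth $C\in|H|$ has a line bundle $\eta$ of order $2$ with $H^0(\mathcal V_{|C}\otimes\eta)=0$. \end{lemm}

\begin{proof} A smooth member of $|H|$ has gonality $7$ by \cite{La}. Let $A$ be a pencil of degree $7$ on it, and define $\mathcal V^\vee=\mathcal V(-H)$ as the kernel of $H^0(A)\otimes\OO_S\to A$. Then $\mathcal V$ has the required Chern classes, and we have $H^0(\mathcal V(-H))=0$ and $\chi(\mathcal V)=\chi(\mathcal V(-H))=7$. In particular $H^0(\mathcal V_{|C})\neq0$.

Assume $\mathcal V_{|C}$ has a quotient line bundle of degree $d\le9$. The kernel of the map from $\mathcal V$ to this quotient has $c_1=0$ and $c_2=d-13<0$. By Bogomolov's inequality it contains $\OO(nH)$ for some $n\ge1$, which contradicts $H^0(\mathcal V(-H))=0$. So $\mathcal V_{|C}$ is semistable, with determinant $\omega_C$.

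By Raynaud \cite{Ra}, the $\xi\in{\rm Pic}^0(C)$ with $H^0(\mathcal V_{|C}\otimes\xi)\neq0$ thus form the support of a divisor in $|2\Theta|$. This divisor contains $0$. It cannot contain all the $2$-torsion points. Indeed, the sections of $2\Theta$ vanishing at these points form a proper subrepresentation of an irreducible representation of the theta group, hence are zero.
\end{proof}

\begin{prop}\label{proptheta} There is $x\in\Q$ such that $6\rho-7\lambda+x\beta$ is effective on $\UU$. \end{prop}

\begin{proof} Let $\mathcal F$ be a nonempty open subset of the moduli space of polarized K3 surfaces $(S,H)$ of genus $11$, which we shrink when needed. Let $\mathcal P\to\mathcal F$ be the space of pairs $(S,C)$ with $C\in|H|$ irreducible with at most one node. It is an open subset of a $\PP^{11}$-fibration, and it contains a general line $\ell$ of a general fiber. By Mukai \cite{Mu}, the map from $\mathcal P$ to the stack of stable curves of genus $11$ is birational.

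We have $\ell\cdot\lambda=12$ and $\ell\cdot\delta_0=84$, hence $\ell\cdot(13\lambda-2\delta_0)=-12=\ell\cdot K_{\mathcal P}$. The ramification divisor of Mukai's map therefore does not dominate $\mathcal F$. So we may assume that this map is \'etale, hence an open immersion. A prime divisor of $\pi(\UU)$ not meeting $\mathcal P$ is disjoint from $\ell$, so its class is a multiple of $7\lambda-\delta_0$. It is thus enough to show that $6\rho-7\lambda$ is effective on $\UU^\circ=\pi^{-1}(\mathcal P)$.

The monodromy group of the smooth curves in a general fiber of $\mathcal P\to\mathcal F$ is normal in ${\rm Sp}_{22}(\mathbb F_2)$ and contains a transvection. It is therefore the whole of this simple group, and the general fiber of $\UU^\circ\to\mathcal F$ is irreducible.

Choose a connected finite \'etale cover $\mathcal F'\to\mathcal F$ over which $H$ and the bundle $\mathcal V$ of Lemma \ref{lemmV} are defined. On the irreducible stack $\UU^\circ\times_{\mathcal F}\mathcal F'$, the complex $Rf_*(\mathcal V\otimes\eta)$ has rank $0$ and is generically acyclic. The opposite of its first Chern class is thus effective. As $\mathcal V$ is trivial on exceptional lines, Grothendieck--Riemann--Roch gives
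$$-c_1(Rf_*(\mathcal V\otimes\eta))=\rho/2-c_1(Rf_*\mathcal V).$$
Let $h$ be the hyperplane class of $|H|$. Modulo ${\rm Pic}(\mathcal F')$ we have $\lambda=12h$, and the Koszul resolution of the universal curve gives $c_1(Rf_*\mathcal V)=\chi(\mathcal V(-H))\,h=7h$. So $6\rho-7\lambda$ is effective after shrinking $\mathcal F$, and we conclude by pushing forward to $\UU^\circ$.
\end{proof}

\begin{proof} {\it (Theorem \ref{thmdiv} implies Theorem \ref{mainthm})} The class $\beta$ is effective, as the divisor of hexagonal curves has slope $7$ \cite{HM}. For any $\epsilon\in\Q$ we have
$$(48+6\epsilon)K=(48K-19\beta)+\epsilon(6\rho-7\lambda+x\beta)+(19+12\epsilon-x\epsilon)\beta+\epsilon\lambda.$$
Taking $\epsilon>0$ small, we see that $K-\epsilon'\lambda$ is effective on $\UU$ for some $\epsilon'>0$. Remove the boundary components from a $\Q$-divisor in this class, and take the closure in $\Rb_{11}$. We obtain an effective $\Q$-divisor
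$$M=a\lambda-b'\delta_0'-b''\delta_0''-c\rho-\sum_\Delta b_\Delta\,\delta_\Delta,\qquad a<13,\quad b',b''\ge2,\quad c\ge3,$$
with no boundary component. Here $\Delta$ runs over the components of the $\pi^{-1}(\Delta_i)$ for $1\le i\le5$, and $\pi^*\delta_i$ is the sum of the three corresponding $\delta_\Delta$.

We bound $b_\Delta$ with the test curves of \cite[\S1.2]{FL}. Glue a fixed general pointed curve of genus $11-i$ at a base point of a general pencil of curves of genus $i$ on a K3 surface (of plane cubics if $i=1$). The resulting curves cover $\Delta_i$ and have degree $-1$ on $\delta_i$. Their degrees $(l,n)$ on $(\lambda,\delta_0)$ are $(1,12)$ for $i=1$, and $(i+1,6i+18)$ otherwise. Lift them to $\Delta$ by fixing $\eta$ on the constant component. The lifts cover $\Delta$, so they meet $M$ nonnegatively.

If $\eta$ is trivial on the moving component, we get $b_\Delta\ge2n-13l\ge11$. Otherwise, the lift has degree $4^i-1$ over the pencil, degree $(2\cdot4^{i-1}-1)n$ on $\delta_0'+\delta_0''$ and degree $4^{i-1}n$ on $\rho$. We get
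$$b_\Delta\,\ge\,\frac{7\cdot4^{i-1}-2}{4^i-1}\,n-13\,l\,\ge\,5.$$
The coefficient of $\delta_\Delta$ in $K_{\Rb_{11}}$ is $-2$ or $-3$ \cite[\S1]{FL}. So $K_{\Rb_{11}}-(13-a)\lambda$ is effective, and $K_{\Rb_{11}}$ is big. By \cite[Thm.\ 6.1]{FL}, the pluricanonical forms on the smooth locus of $\Rb_{11}$ extend to any desingularization, which proves the theorem.
\end{proof}

\section{Properties of the Desargues curve}\label{sectdesargues}

Let $X$ be the stable curve of genus $11$ made of $20$ lines $P_j^\varepsilon$ and $Q_j^\varepsilon$, with $j\in\Z/5$ and $\varepsilon=\pm1$, meeting at the $30$ nodes
$$a_j^\varepsilon=P_{j-2}^\varepsilon\cap P_{j+2}^{-\varepsilon},\qquad b_j^\varepsilon=Q_{j-1}^\varepsilon\cap Q_{j+1}^{-\varepsilon},\qquad c_j^\varepsilon=P_j^\varepsilon\cap Q_j^\varepsilon.$$
Let $\eta$ be obtained by gluing the trivial bundles of the lines by $-1$ at the $b_j^\varepsilon$, and by $1$ at the other nodes. In this section and the next, $E$, $F$, $G$, $B$, $\partial$, $\varphi$ and $\tau$ are the vector spaces and maps attached to $(X,\eta)$ by the definitions of \S\ref{secttensor}. \ps

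The {\it value} of a section of $\omega$ or $L$ at a node will mean its residue on the first line written above, multiplied by $-1$ for the nodes $b_j^\varepsilon$. A section of $L^2=\omega^2$ also has a value at each node, and this identifies $H^0(L^2)$ with $\C^{30}$.

Let $D$ be the set of the $15$ symbols $a_j,b_j,c_j$. For two signs $s$ and $t$, let $W_{st}$ be the space of functions $w$ on $D$ satisfying, for all $j$,
$$w(c_j)+w(a_{j+2})+s\,w(a_{j-2})=0,\qquad w(c_j)+w(b_{j+1})+t\,w(b_{j-1})=0.$$
By the residue theorem we have
$$E=W_{--}\oplus W_{++},\qquad F=W_{-+}\oplus W_{+-},$$
where a pair $(w,w')$ has the value $w(d)+\varepsilon w'(d)$ at the node $d^\varepsilon$. The four summands have dimensions $6,5,5,5$. \ps

Let $\Gamma\simeq\Z/10$ be the group of automorphisms of $(X,\eta)$ generated by $\theta:j\mapsto j+1$ and $\iota:\varepsilon\mapsto-\varepsilon$. It acts freely on the nodes, and $\iota$ sends $(w,w')$ to $(w,-w')$. There is a further automorphism $\nu$, given by $P_j^\varepsilon\mapsto Q_{2j}^\varepsilon$ and $Q_j^\varepsilon\mapsto P_{2j}^\varepsilon$, and lifted to $\eta$ by multiplying by $\varepsilon$ on each line. Up to a global sign, which we ignore, $\nu^*$ maps $W_{st}$ to $W_{ts}$ by
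\begin{equation}\label{eqnu} \nu^*w(a_j)=t\,w(b_{2j}),\qquad\nu^*w(b_j)=w(a_{2j}),\qquad\nu^*w(c_j)=w(c_{2j}).\end{equation}

\begin{lemm}\label{lemmphi} The map $\varphi$ is surjective for $(X,\eta)$. \end{lemm}

\begin{proof} For $n\in\Z/10$, write $P(n)$ and $Q(n)$ for the lines with $j=4n$ and $\varepsilon=(-1)^n$. The edges of the dual graph are $P(n)P(n+1)$, $Q(n)Q(n+3)$ and $P(n)Q(n)$. This is the Desargues graph, which has girth $6$. The bundle $\eta$ is nontrivial on each hexagon $P(n),\dots,P(n+3),Q(n+3),Q(n)$.

Fix a node $e$. Let $Z$ be the tree formed by the two lines through $e$ and their four neighbors, and let $Y$ be the union of the $14$ other lines. Using $\Gamma$ and $\nu$, we may assume that $e$ is $P(0)Q(0)$ or $P(0)P(1)$. In both cases $Y$ is connected and contains the hexagon above for $n=3$. So we have $H^1(Y,\omega_Y\otimes\eta)=0$, and $F\to H^0(L_{|Z})$ is onto.

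Let $u\in H^0(L^2)$ have the value $1$ at $e$ and $0$ at the other nodes. It is supported on the two lines through $e$, with simple zeros at their four other nodes. Choose $s\in F$ nonzero on exactly one line of $Z$, one of the four neighbors. Then $\varphi(s\otimes u)$ is supported at a single node $xy=0$, where it is a nonzero multiple of $2x\,dy-y\,dx=3x\,dy$. As $e$ varies, we obtain all the torsion sections of $\Omega\otimes L^3$.

The quotient of $\Omega\otimes L^3$ by its torsion is the direct sum of the $\OO(1)$ of the $20$ lines. Choose now $s$ nonzero on exactly one of the two lines through $e$. Take a coordinate $z$ on this line with $e$ at $0$ and the other nodes at $\pm1$. Up to scalars we have $s=z$ and $u=1-z^2$, so $\varphi(s\otimes u)=2\,dz$. This section of $\OO(1)$ vanishes at the harmonic conjugate of $e$ with respect to the two other nodes. The three nodes of a line have distinct harmonic conjugates, and we are done.
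\end{proof}

Let $V$ and $V'$ be the hyperplanes of vectors with coordinate sum $0$ in two spaces with bases $(e_m)$ and $(f_m)$ indexed by $\PP^1(\mathbb F_5)$. Define $\alpha:D\to V$ and $\alpha':D\to V'$ by
$$\begin{array}{lll}
\alpha(a_j)=e_j-e_\infty,&\alpha(b_j)=e_{j+1}-e_{j-1},&\alpha(c_j)=e_{j-2}-e_{j+2},\\[2pt]
\alpha'(a_j)=f_{j-2}-f_{j+2},&\alpha'(b_j)=f_j-f_\infty,&\alpha'(c_j)=f_{j-1}-f_{j+1}.
\end{array}$$
These satisfy the relations defining $W_{-+}$ and $W_{+-}$ respectively. This identifies $F^\vee$ with $V\oplus V'$, the value at $d^\varepsilon$ being the vector $p(d^\varepsilon)=\alpha(d)+\varepsilon\alpha'(d)$. We view an element $T$ of $\Sym^3F$ as a linear form on $\Sym^3(V\oplus V')$. Then $\partial T\in F^{30}$ is the family of linear forms $w\mapsto T(p(e)^2w)$, indexed by the nodes $e$. \ps

The group ${\rm PSL}_2(\mathbb F_5)$ has two orbits on the $3$-element subsets of $\PP^1(\mathbb F_5)$. We denote by $\mathcal T$ the one formed by the $\{\infty,j,j+1\}$ and the $\{j,j+1,j+3\}$.

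The $q_{mn}=(e_m-e_n)^2$ form a basis of $\Sym^2V$, and the $q'_{mn}=(f_m-f_n)^2$ a basis of $\Sym^2V'$. So there is an isomorphism $\Psi:\Sym^2V\to\Sym^2V'$ with $\Psi(\alpha(d)^2)=\alpha'(d)^2$ for all $d$. On pairs of indices it is the permutation
$$\{\infty,j\}\mapsto\{j-2,j+2\}\mapsto\{j-1,j+1\}\mapsto\{\infty,j\}.$$
This permutation commutes with $z\mapsto z+1$ and $z\mapsto-1/z$, hence with ${\rm PSL}_2(\mathbb F_5)$.

\begin{lemm}\label{lemmT} The kernel of $\partial$ has the basis $T,\nu^*T$, where $T$ is defined as follows. It satisfies $\iota T=-T$. On $\Sym^3V'$, it is the sum of the coefficients of the $f_kf_lf_m$ with $\{k,l,m\}\in\mathcal T$. For $w\in V'$ and $q\in\Sym^2V$ we have $T(wq)=-T(w\Psi(q))$. In particular, $\dim B=12$. \end{lemm}

\begin{proof} As $\nu^*$ exchanges the two eigenspaces of $\iota$ in $\Sym^3F$, it is enough to consider an element $T$ with $\iota T=-T$. This is a linear form on $\Sym^3V'\oplus(V'\otimes\Sym^2V)$. The equation $\partial T=0$ means that $T$ kills $(\alpha(d)^2+\alpha'(d)^2)V'$ and $\alpha(d)\alpha'(d)V$ for all $d$. The first condition is the formula $T(wq)=-T(w\Psi(q))$. The second then says that $T$ kills the subspaces $\alpha'(d)\Psi(\alpha(d)V)$ of $\Sym^3V'$, which are permuted transitively by ${\rm PSL}_2(\mathbb F_5)$.

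The space $\alpha(a_0)V$ is spanned by $q_{\infty0}$ and the $q_{0k}-q_{\infty k}$ for $1\le k\le4$. So the subspace for $d=a_0$ is spanned by the products of $f_3-f_2$ with
$$q'_{23},\qquad q'_{24}-q'_{34},\qquad q'_{13}-q'_{12},\qquad q'_{\infty1}-q'_{04},\qquad q'_{\infty4}-q'_{01}.$$
The first product shows that $T$ kills the $15$ linearly independent cubes $(f_m-f_n)^3$. The coefficients of the $20$ squarefree monomials vanish on these cubes. They are linearly independent on the $35$-dimensional space $\Sym^3V'$, as the second product involves only one of them. So $T$ is a linear combination of these coefficients, with weights $T_{klm}$. The four last products give
$$T_{234}=T_{123}=0,\quad T_{\infty13}-T_{\infty12}-T_{034}+T_{024}=0,\quad T_{\infty34}-T_{\infty24}-T_{013}+T_{012}=0.$$
Together with their translates, these say that $T_{klm}=0$ outside $\mathcal T$, and that all the translates of $T_{\infty12}=T_{024}$ and $T_{\infty34}=T_{013}$ hold. The action of ${\rm PSL}_2(\mathbb F_5)$ on $\mathcal T$ is primitive, its stabilizers being maximal subgroups of order $6$. So the solutions are the weights which are constant on $\mathcal T$ and zero elsewhere. The last assertion follows from Lemma \ref{lemmphi}.
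\end{proof}

We next construct linear forms on $B$. For a map $v:D\to V'$, set
$$\ell_v(s\otimes u)=\sum_{d,\varepsilon}\varepsilon\,u(d^\varepsilon)\,s(v(d))\qquad(s\in F,\ u\in H^0(L^2)).$$
We have $\ell_v(s\otimes s^2)=4\sum_ds(\alpha(d))\,s(\alpha'(d))\,s(v(d))$. So $\ell_v$ defines a linear form on $B$ as soon as $\sum_d\alpha(d)\otimes\alpha'(d)v(d)=0$ in $V\otimes\Sym^2V'$.

Write $z_j=f_j-f_\infty$, and fix $\xi$ with $\xi^5=1$. We only consider maps $v$ such that $v(a_j)$, $v(b_j)$, $v(c_j)$ are obtained from $v(a_0)$, $v(b_0)$, $v(c_0)$ by adding $j$ to the indices and multiplying by $\xi^j$. The condition above is then the single equation
\begin{equation}\label{eqv}(z_3-z_2)v(a_0)+z_4v(b_4)-z_1v(b_1)+(z_1-z_3)v(c_2)+(z_4-z_2)v(c_3)=0.\end{equation}
Fix a primitive fifth root of unity $\zeta$. Expanding \eqref{eqv} shows that it has the following solutions, given by their values at $a_0$, $b_0$, $c_0$. For $\xi=1$ we have
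\begin{align*}
v_0&=(-z_0+2z_1+2z_4,\ \ -z_1+2z_2+2z_3-z_4,\ \ z_2-z_3),\\
v_*&=(z_2+z_3,\ \ -z_0+2z_2+2z_3,\ \ z_1-z_4).
\end{align*}
For $\xi=\zeta^k$ with $1\le k\le4$, and with $m=2+\xi+\xi^4$, we have
\begin{align*}
v_k(a_0)&=-z_0+(\xi^2+\xi^3)(z_1+z_4)-m(\xi^2z_2+\xi^3z_3),\\
v_k(b_0)&=mz_0-\xi z_1-z_2-z_3-\xi^4z_4,\\
v_k(c_0)&=(\xi-\xi^4)z_0-m(\xi z_1-\xi^4z_4)+\xi^2z_2-\xi^3z_3.
\end{align*}
We denote by $\ell_0,\ell_*,\ell_1,\dots,\ell_4$ the associated linear forms on $B$, and by $\ell_0',\ell_*',\ell_1',\dots,\ell_4'$ their compositions with $\nu^*$. All are eigenvectors of $\theta$. The first six are fixed by $\iota$, and the last six are negated by it. \ps

Let $t$ be a first order deformation of $(X,\eta)$. Differentiating $\partial$ along $t$ gives a natural map $\mu_t:\ker\partial\to B$, linear in $t$. Let $\mathfrak t$ be the space of those $t$ with $\theta t=t$ and $\iota t=-t$. It is stable under $\nu$. It has a basis $t_a,t_b,t_c$, where $t_a$ smooths exactly the nodes $a_j^\varepsilon$, and similarly for $t_b$ and $t_c$.

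\begin{lemm}\label{lemmdef} The two maps $\mathfrak t\to\C^2$ sending $t$ to $(\ell_0,\ell_*)(\mu_tT)$ and to $(\ell_0',\ell_*')(\mu_t\nu^*T)$ are surjective. \end{lemm}

\begin{proof} By symmetry under $\nu$, it is enough to treat the first map. The versal deformation of $X$ has coordinates $t_e$, and the equation $xy=t_e$ near the node $e$. In a flat trivialization of $\eta$ near $e$, a section of $L$ has an expansion
$$s=(s_0+s_1x+s_{-1}y+s_2x^2+s_{-2}y^2+\cdots)\,dx/x.$$
By Cauchy's theorem on each pair of pants, the $30$ constant coefficients $s_0$ satisfy the same linear relations as on $X$. They trivialize the bundle $f_*L$. In the same way, the constant coefficients trivialize $f_*L^2$ near the origin. The constant coefficient of $s^2$ is $s_0^2+2t_es_1s_{-1}+O(t_e^2)$.

The derivative of $\partial T$ with respect to $t_e$ is therefore supported at $e$, where it is the linear form $w\mapsto2T(nn'w)$. Here $n,n'\in F^\vee$ are the forms $s\mapsto s_{\pm1}$ on $X$. Together with $p(e)$, they span the two planes of $F^\vee$ corresponding to the lines through $e$. As $\partial T=0$, the form $T(\,\cdot\,w)$ vanishes on the symmetric square of each of these planes. Up to a nonzero factor, we may thus replace $n$ and $n'$ by the vectors $p$ of one other node on each line.

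For $e=a_0^+$ we take the nodes $c_3^+$ and $c_2^-$. For $e=b_0^+$ we take $c_4^+$ and $c_1^-$. Let $w=\sum w_mf_m$ be in $V'$. By Lemma \ref{lemmT} we have $T(nn'w)=\frac12T(qw)$, with respectively
\begin{align*}
q&=q'_{12}+q'_{13}+q'_{24}+q'_{34}-q'_{23}-q'_{14}-q'_{\infty0},\\
q&=q'_{02}+q'_{03}+q'_{\infty2}+q'_{\infty3}-q'_{23}-q'_{14}-q'_{\infty0}.
\end{align*}
Moreover, we have $T(q'_{ij}w)=-2(w_k+w_l)$, where $\{i,j,k\}$ and $\{i,j,l\}$ are the two elements of $\mathcal T$ containing $\{i,j\}$. So $T(nn'w)$ is $2(w_2+w_3)$ for $e=a_0^+$, and $-2(w_1+w_2+w_3+w_4)$ for $e=b_0^+$.

By $\Gamma$-equivariance, the ten nodes of an orbit contribute equally to $\ell_0(\mu_tT)$ and to $\ell_*(\mu_tT)$. Substituting the values of $v_0$ and $v_*$ for $w$, we find that $t_a$ and $t_b$ are sent to nonzero multiples of $(0,4)$ and $(-4,-8)$.
\end{proof}

\section{Semistability of $\tau$}\label{sectss}

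We keep the notations of \S\ref{sectdesargues}, and first determine $G$. The two eigenspaces of $\iota$ in $G$ are exchanged by $\nu^*$. An element fixed by $\iota$ has the form $\gamma=\gamma'+\gamma''$, with $\gamma'\in W_{--}\otimes W_{-+}$ and $\gamma''\in W_{++}\otimes W_{+-}$. We view $\gamma^\pm=\gamma'\pm\gamma''$ as functions on $D\times D$.

The restriction of $\gamma$ to a line is an element of $H^0(\OO(1))^{\otimes2}$ with zero product and zero Gaussian, hence is zero. At a node, the torsion part of the Gaussian of $\gamma$ is $(\gamma(n,n')-\gamma(n',n))\,x\,dy$, with $n$ and $n'$ as in the proof of Lemma \ref{lemmdef}. We may again replace $n$ and $n'$ by neighboring nodes, taking into account the gluing sign of $\eta$. So the following eight expressions vanish, as do their translates by $\theta$:
\begin{equation}\label{eqG}
\begin{gathered}
\gamma^+(c_0,c_0),\quad\gamma^+(a_0,a_0),\quad\gamma^+(b_0,b_0),\quad\gamma^+(c_0,a_2),\quad\gamma^+(c_0,b_1),\\
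\gamma^+(a_2,b_1)-\gamma^+(b_1,a_2),\quad\gamma^-(c_2,c_3)-\gamma^-(c_3,c_2),\quad\gamma^-(c_1,c_4)+\gamma^-(c_4,c_1).
\end{gathered}
\end{equation}
The last three come from the nodes $c_0^+$, $a_0^+$ and $b_0^+$. \ps

We say that a function $w$ on $D$ has {\it weight} $i\in\Z/5$ if adding $1$ to the index multiplies it by $\zeta^i$. We then represent it by the triple $(w(a_0),w(b_0),w(c_0))$. Set $C_i=\zeta^i+\zeta^{-i}$ and $S_i=\zeta^i-\zeta^{-i}$. We have the following bases, in which $g_a$ and $g_b$ have weight $0$ and the other indices are the weights:
$$\begin{array}{ll}
W_{--}:&g_a=(1,0,0),\quad g_b=(0,1,0),\quad g_i=(1,C_i,-S_{2i})\ \ (i\ne0),\\[2pt]
W_{++}:&h_0=(1,1,-2),\quad h_i=(C_i,C_{2i},1)\ \ (i\neq0),\\[2pt]
W_{-+}:&x_i=(1,S_i,-S_{2i}),\\[2pt]
W_{+-}:&y_i=(-S_{2i},1,-S_i).
\end{array}$$
The $\iota$-invariant tensors of total weight $n$ in $E\otimes F$ have the basis
\begin{equation}\label{eqbasis} g_a\otimes x_n,\quad g_b\otimes x_n,\quad g_i\otimes x_{n-i}\ \ (1\le i\le4),\quad h_i\otimes y_{n-i}\ \ (0\le i\le4).\end{equation}
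Let $G_n$ be the intersection of their span with $G$.

\begin{lemm}\label{lemmG} Each $G_n$ has dimension $3$. So $\dim G=30$, and the multiplication map and the Gaussian map of $\omega$ and $L$ are surjective for $(X,\eta)$. \end{lemm}

\begin{proof} Table \ref{tableG} gives, for $n=0$ and $n=1$, the matrix of the forms \eqref{eqG} in the basis \eqref{eqbasis}, reduced by the morphism $\Z[\zeta]\to\mathbb F_{11}$ with $\zeta\mapsto3$. Both matrices have rank $8$, and a basis of the kernel is written below each of them. By Galois conjugation we get $\dim G_n\le3$ for all $n$, hence $\dim G\le30$. On the other hand we have $\dim G\ge110-30-50$, with equality only if the two maps are surjective.
\end{proof}

\begin{table}[htp]
{\scriptsize\setlength{\arraycolsep}{2.2pt}\renewcommand{\arraystretch}{1.2}
$\begin{array}{rrrrrr|rrrrr}
0&0&-5&-1&-1&-5&0&-1&4&-4&1\\
1&0&1&1&1&1&0&-5&3&-3&5\\
0&0&-4&-1&1&4&1&3&-4&-4&3\\
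0&0&2&-3&4&3&0&-2&3&-4&-3\\
0&0&-5&-2&3&-1&-2&4&5&-2&3\\
0&-1&-3&4&4&-3&1&-5&3&1&-2\\
0&0&-5&4&-4&5&0&1&5&5&1\\
0&0&-4&4&4&-4&0&3&5&-5&-3\\ \hline\hline
-3&1&5&-4&-4&5&0&1&0&0&-1\\
4&2&5&1&1&5&0&0&1&-1&0\\
0&0&3&5&-5&-3&3&1&1&1&1
\end{array}
\qquad\quad
\begin{array}{rrrrrr|rrrrr}
0&0&0&-4&1&-4&-2&0&-1&4&-4\\
1&0&1&1&1&1&-4&0&1&3&4\\
0&-1&0&3&-1&-5&1&3&-4&-4&3\\
0&0&-4&-5&3&5&-5&0&-2&3&-4\\
0&0&0&-4&2&1&5&1&4&5&-2\\
-3&2&1&2&5&2&-5&-3&-2&-5&0\\
0&0&0&4&0&-4&3&0&-1&0&4\\
0&0&0&-1&2&-1&3&0&3&3&1\\ \hline\hline
4&3&3&-5&-2&4&1&-3&0&0&0\\
3&5&-4&-2&-1&-4&0&2&1&1&1\\
-4&-5&4&-4&4&3&0&0&1&0&-1
\end{array}$}
\medskip
\caption{{\small Equations and bases modulo $11$ of $G_0$ (left) and $G_1$ (right).}}\label{tableG}
\end{table}

As the matrices have maximal rank modulo $11$, the displayed kernel vectors lift to bases of $G_0$ and $G_1$ with coordinates in the localization of $\Z[\zeta]$ at our prime. We fix such bases. \ps

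We now compute some coefficients of $\tau$. For $0\le k\le4$, define a linear form $[w,k]$ on $G_n$ by
$$[w,k](\gamma)=\begin{cases}\frac1{10}\,\ell_k(\tau(w\otimes\gamma))&\text{for }w\in W_{--},\\[2pt]
\frac1{10}\,\ell_k(\tau(w\otimes\nu^*\gamma))=\frac1{10}\,\ell'_k(\tau((\nu^*)^{-1}w\otimes\gamma))&\text{for }w\in W_{++}.\end{cases}$$
Let $R_k(j)$ be the triple obtained from $(v_k(a_0),v_k(b_0),v_k(c_0))$ by applying $y_j$, that is, by substituting $\zeta^{jm}$ for $z_m$. For three triples, write $\langle p,q,r\rangle=\sum_ip_iq_ir_i$.

The form $\ell_k$ only involves the component of $F$ in $W_{+-}$. Assume that $k$, the weight of $w$, and the weight of $\gamma$ (resp.\ $\nu^*\gamma$) have sum $0$. The ten terms of each $\Gamma$-orbit in the sum defining $\ell_k$ are then equal, and we obtain the following rules for the coefficients of $[w,k]$ in the basis \eqref{eqbasis}.
\begin{itemize}
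\item For $w\in W_{--}$, the first six are zero and the last five are the $\langle w,h_i,R_k(n-i)\rangle$.
\item For $w\in W_{++}$, the first six are the $\langle w,\nu^*g_i,R_k(2n-2i)\rangle$, with $i$ counted as $0$ for $g_a$ and $g_b$, and the last five are zero.
\end{itemize}
We have used $\nu^*x_j=y_{2j}$. By \eqref{eqnu}, $\nu^*$ acts on the triples of $W_{--}$ by $(p,q,r)\mapsto(-q,p,r)$. Modulo $11$ we have $(C_1,C_2,S_1,S_2)=(-4,3,-1,4)$, and we find Table \ref{tabletau}.

\begin{table}[htp]
{\small\renewcommand{\arraystretch}{1.25}
$\begin{array}{c||c|c|c|c|c}
j&0&1&2&3&4\\ \hline
R_0(j)&(3,2,0)&(2,-1,4)&(5,0,1)&(5,0,-1)&(2,-1,-4)\\
R_3(j)&(0,0,4)&(0,-5,-2)&(-1,-4,-4)&(5,2,5)&(2,-1,-1)\\
R_4(j)&(0,0,-1)&(2,4,1)&(3,-5,3)&(0,-1,-1)&(1,3,3)
\end{array}$

\bigskip
$\begin{array}{c|l|l|l}
n&\text{form}&\text{last five or first six coefficients}&\text{values on the basis of }G_n\\ \hline
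0&r_1=[g_1,4]&(3,3,-1,5,-5)&(-3,5,0)\\
0&r_2=[g_2,3]&(-3,-5,-3,5,1)&(5,3,0)\\
0&r_3=[h_2,3]&(0,0,-1,0,-4,-1)&(-5,-3,-2)\\ \hline
1&s_1=[g_a,4]&(2,0,3,0,-1)&(2,2,4)\\
1&s_2=[g_b,4]&(4,0,-1,4,-4)&(4,-1,3)\\
1&s_3=[g_1,3]&(4,-5,5,5,2)&(-3,2,3)\\
1&s_4=[h_0,3]&(-4,1,-1,-3,-1,4)&(-5,-1,5)\\
1&s_5=[h_4,4]&(-4,1,4,-2,4,5)&(-1,1,0)\\
1&s_6=[h_3,0]&(0,-4,-5,0,1,1)&(-3,-5,-4)
\end{array}$}
\medskip
\caption{{\small Some coefficients of $\tau$ modulo $11$.}}\label{tabletau}
\end{table}

Denote by $|\cdots|$ the determinant of three linear forms on $G_n$. Modulo $11$, the six determinants occurring in
\begin{equation}\label{eqPi}\Pi=|r_1r_2r_3|^{11}\ |s_1s_2s_3|^9\ |s_1s_2s_6|^6\ |s_3s_4s_6|^{13}\ |s_3s_5s_6|^{14}\ |s_3s_4s_5|^2\end{equation}
are respectively $2$, $4$, $4$, $-3$, $-5$ and $-2$. So we have $\Pi\ne0$.

\begin{lemm}\label{lemmss} For $t$ general in $\mathfrak t$, the map $\mu_t$ is injective and the tensor $\tau_t:E\otimes G\to B/\operatorname{im}\mu_t$ induced by $\tau$ is semistable. \end{lemm}

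\begin{proof} The vectors $\mu_tT$ and $\mu_t\nu^*T$ are nonzero by Lemma \ref{lemmdef}. They are fixed by $\theta$ and have opposite signs under $\iota$. So $\mu_t$ is injective, and $\Gamma$ acts on the $10$-dimensional space $B_t=B/\operatorname{im}\mu_t$.

The dual of $B_t$ contains the $\ell_k$ and $\ell_k'$ for $k\neq0$, which are nonzero by Table \ref{tabletau} and Galois conjugation. By Lemma \ref{lemmdef}, it also contains nonzero forms $\ell_0+u\ell_*$ and $\ell_0'+u'\ell_*'$, where $u$ and $u'$ are nonconstant rational functions of $t$. These ten forms belong to distinct characters of $\Gamma$, so they are a basis of $B_t^\vee$.

Consider the four Galois conjugates of the expression \eqref{eqPi}, together with their four transforms by $\nu^*$. Each is a nonzero product of determinants of coefficients of $\tau$. In each determinant, at most one row involves a $\theta$-invariant form on $B$. Replace this form by $\ell_0+u\ell_*$ or $\ell_0'+u'\ell_*'$, according to its sign under $\iota$. The determinant is a nonzero linear function of that form, so it remains nonzero for $t$ general. The product $\widetilde\Pi$ of the eight expressions is now a homogeneous polynomial on ${\rm Hom}(E\otimes G,B_t)$ with $\widetilde\Pi(\tau_t)\ne0$.

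Let us count what occurs in $\Pi$.
\begin{itemize}
\item In $G$: the space $G_0$ occurs $11$ times, and $G_1$ occurs $44$ times.
\item In $E$: the vectors $g_a$ and $g_b$ only occur through $g_a\wedge g_b$, and do so $15$ times. The vector $h_0$ occurs $15$ times. The $g_i$ with $i\ne0$ occur $22+38=60$ times in total, and the $h_i$ with $i\neq0$ occur $11+16+33=60$ times.
\item In $B^\vee$: a $\theta$-invariant form occurs $33$ times, and the other forms occur $132$ times in total.
\end{itemize}
Galois conjugation permutes transitively the four nonzero weights, and $\nu^*$ exchanges the eigenspaces of $\iota$ in $G$ and in $B$. So in $\widetilde\Pi$, the determinant of each $\Gamma$-eigenspace occurs $120$ times for $E$, $44$ times for $G$, and $132$ times for $B_t$. It follows that $\widetilde\Pi$ is invariant under the centralizer of $\Gamma$ in $\SL(E)\times\SL(G)\times\SL(B_t)$.

Assume that $\tau_t$ is not semistable. By Kempf \cite[\S3]{Ke}, the weighted flags of $E$, $G$ and $B_t$ defined by an optimal destabilizing one-parameter subgroup are unique. They are thus stable under $\Gamma$, which fixes $\tau_t$. Splitting them equivariantly, we get a one-parameter subgroup which commutes with $\Gamma$ and sends $\tau_t$ to $0$ in the limit. This contradicts $\widetilde\Pi(\tau_t)\neq0$.
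\end{proof}

\begin{proof} {\it (Proof of Proposition \ref{propss})} Deform $(X,\eta)$ over a disc, with tangent vector a general $t\in\mathfrak t$. The nearby fibers are smooth. By Lemmas \ref{lemmphi} and \ref{lemmG}, the three surjectivity assertions hold near the origin, so $G$ and $\ker\varphi$ extend to vector bundles. As $\mu_t$ is injective, $\partial$ is injective on the nearby fibers, and the limit of its image at the origin is the inverse image of $\operatorname{im}\mu_t$ in $\ker\varphi$. The tensors of the nearby fibers therefore converge to $\tau_t$. We conclude by Lemma \ref{lemmss}, since all these conditions are open and $\UU$ is irreducible.
\end{proof}

\section{Surjectivity of $\varphi$ in codimension one}\label{sectsurj}

It remains to prove Proposition \ref{propsurj}. We will use two known results about a smooth curve $C$ of genus $g$ and a line bundle $M$ on $C$.
\begin{itemize}
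\item[(GL)] If $M$ is very ample of degree $\ge2g+1-\Cliff(C)$, then the map $\Sym^2H^0(M)\to H^0(M^2)$ is onto \cite[Thm.\ 1]{GL}.
\item[(BEL)] If $\Cliff(C)\ge2$ and $\deg M\ge4g+1-2\Cliff(C)$, then the Gaussian map of $\omega_C$ and $M$ is onto \cite[Thm.\ 2]{BEL}.
\end{itemize}

We start with a general remark. Let $(X,\eta)$ be a point of $\UU$ such that $L$ embeds $X$ in $\PP^9$, with conormal bundle $N^\vee$ of rank $8$. The kernel of $H^0(L)\otimes H^0(L^2)\to H^0(L^3)$ is $H^0(\Omega_{\PP^9}(3)_{|X})$. On this kernel, $\varphi$ is $3$ times the natural map to $H^0(\Omega_X(3))$. So $\varphi$ is onto if $H^1(N^\vee(3))=0$, that is, by duality, if every morphism
$$\psi:N^\vee(2)\longrightarrow\eta^{-1}$$
is zero. As $H^0(\eta^{-1})=0$, such a $\psi$ kills the differentials of the quadrics containing $X$. These quadrics form a space of dimension $\ge55-30=25$. So $\psi$ vanishes near a smooth point $z$ of $X$ provided that
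\begin{equation}\label{eq17}\text{the quadrics containing $X$ and singular at $z$ form a space of dimension}\le17.\end{equation}

\begin{lemm} The map $\varphi$ is surjective on $\mathcal R_{11}$ outside a subset of codimension $\ge2$. \end{lemm}

\begin{proof} A curve of genus $11$ and Clifford index $\le3$ has a $g^1_5$, a $g^2_7$ or a $g^3_9$. These have Brill--Noether number $\le-2$, so such curves have codimension $\ge2$ by \cite{EH}. If $\eta\simeq\OO(A-A')$ with $A,A'$ effective of degree $3$, then $2A-2A'$ is a nonzero principal divisor. By Lemma \ref{lemmhur} below, such pairs $(C,\eta)$ depend on at most $25$ parameters.

Outside these two loci, $L$ and $L(-z)$ are very ample and nonspecial for any $z$, and (GL) applies to $L(-z)$. The space in \eqref{eq17} is the kernel of $\Sym^2H^0(L(-z))\to H^0(L^2(-2z))$, so it has dimension $45-28=17$.
\end{proof}

\begin{lemm} The map $\varphi$ is surjective at a general point of each of $\Delta_0'$, $\Delta_0^{\rm ram}$ and $\Delta_0''$. \end{lemm}

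\begin{proof} The Desargues curve lies in the closure of $\Delta_0'$, so the first case follows from Lemma \ref{lemmphi}. In the two other cases, $(C,x,y)$ is a general point of the $29$-dimensional space $\mathcal M_{10,2}$, and $\Cliff(C)=4$. \ps

{\it The divisor $\Delta_0^{\rm ram}$.} The bundle $M=L_{|C}=\omega_C\otimes\eta_C^{-1}$ has degree $19$, and $H^0(L)=H^0(M)$. We claim that $H^1(M(-x-A))=0$ for all effective $A$ of degree $3$. Otherwise $\eta_C(x+A)\simeq\OO(A')$ with $A'$ effective, and $x-y+2A-2A'$ is principal. By Lemma \ref{lemmhur}, $(C,x,y)$ would then depend on at most $25$ parameters.

It follows that $L$ embeds $X$, as the union of $C$ and of its secant line $\Lambda$ through $x$ and $y$. Fix $z\in C\smallsetminus\{x,y\}$. By the claim, $M(-z)$ and $M(-z-x)$ are very ample and nonspecial, and (GL) applies to both. The model of $C$ in $\PP^8$ defined by $M(-z)$ thus lies on $45-27=18$ independent quadrics, of which $36-25=11$ are singular at $x$. Their differentials at $x$ span the $7$-dimensional conormal space of $C$. The line through $x$ and $y$ is not tangent to $C$ at $x$, again by the claim, so it is not contained in all these quadrics. This proves \eqref{eq17}.

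So $\psi$ vanishes on $C$, and it is given by a morphism $N^\vee(2)_{|\Lambda}\to\eta^{-1}_{|\Lambda}(-x-y)=\OO_\Lambda(-3)$. But $N^\vee(2)_{|\Lambda}$ is a subsheaf of $N_\Lambda^\vee(2)=\OO_\Lambda(1)^8$, of colength $1$ at $x$ and at $y$. It contains $\OO_\Lambda(-1)^8$, and we get $\psi=0$. \ps

{\it The divisor $\Delta_0''$.} Here $H^0(L)=H^0(\omega_C)$, and $H^0(L^2)$ consists of the sections of $\omega_C^2(2x+2y)$ with equal leading coefficients at $x$ and $y$. The space $H^0(\Omega\otimes L^3)$ is an extension of $H^0(\omega_C^4(3x+3y))$ by a line of torsion sections. Modulo this line, $\varphi(s\otimes u)$ is $2us'-su'$ in any local coordinate of $C$.

By (BEL), the image of $H^0(\omega_C)\otimes H^0(\omega_C^2)$ is $H^0(\omega_C^4)$. Take $u$ with a simple pole at $x$ and no pole at $y$. We get a pole of order $2$ at $x$ if $s(x)\neq0$, and of order $1$ if $s$ has a simple zero at $x$. If $u$ has two double poles and $s(x)\ne0=s(y)$, we get a pole of order $3$ at $x$ and of order $\le2$ at $y$. Exchanging $x$ and $y$, we see that $\varphi$ is onto modulo torsion.

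Let $p$ and $q$ be local coordinates at $x$ and $y$. The completion of $\Omega$ at the node is $\C[[p]]dp\oplus\C[[q]]dq\oplus\C\,p\,dq$. With the notation for expansions used in Lemma \ref{lemmdef}, the coefficient of $p\,dq$ in $\varphi(s\otimes u)$ is $3(u_1s_{-1}-u_{-1}s_1)$. It vanishes for $u\in H^0(\omega_C^2)$. Take $u$ with a simple pole at $x$ and no pole at $y$, and $s$ vanishing to order $\ge2$ at $x$ with $s(y)\neq0$. Then this coefficient is nonzero, whereas $2us'-su'$ has no pole. Subtracting a suitable element of $H^0(\omega_C)\otimes H^0(\omega_C^2)$, we obtain a nonzero torsion section.
\end{proof}

These two lemmas prove Proposition \ref{propsurj}. Their proofs relied on the following dimension count.

\begin{lemm}\label{lemmhur} Fix $g\ge2$, $n\ge2$ and nonzero integers $m_1,\dots,m_n$. The locus of $(C,x_1,\dots,x_n)$ in $\mathcal M_{g,n}$ such that $\sum m_ix_i$ is principal has dimension $\le2g-3+n$. \end{lemm}

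\begin{proof} Let $h$ be a function with this divisor. The form $dh/h$ has $2g-2+n$ zeros, so $h$ has at most $2g-2+n$ critical values in $\C^\times$. After scaling $h$, we may assume that one of them is $1$. By Riemann's existence theorem, the others determine $(C,h)$ up to finitely many choices.
\end{proof}

\end{document}
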